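\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Fix}{Fix}

\title[Centralizers of generic non-invertible maps]{Smale's centralizer problem for smooth maps of degree at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

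\begin{document}

\begin{abstract}
We consider Smale's centralizer problem for non-invertible maps of a closed manifold of any dimension. We prove that a $C^\infty$-generic self-map whose degree has absolute value at least two commutes with no dominant smooth map other than its own iterates. A generic smooth non-invertible self-covering of an oriented manifold commutes only with its iterates and with the constant maps to its fixed points. For every $2\le r\le\infty$, a $C^r$-generic non-invertible self-covering has trivial centralizer among $C^2$ local diffeomorphisms. No expansion or hyperbolicity is assumed, and no closing lemma is used.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main results}

Let $M$ be a closed connected smooth manifold of dimension $d\ge1$. This paper is about the equation
\begin{equation}\label{eq:comm}
g\circ f=f\circ g,
\end{equation}
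in which $f\colon M\to M$ is given and $g\colon M\to M$ is unknown. The iterates $f^j$, $j\ge0$, are solutions, and so is the constant map to any fixed point of $f$. Smale's twelfth problem \cite{Smale} asks whether every diffeomorphism can be $C^r$-approximated by one that commutes with no diffeomorphism other than its powers. We study the same question for non-invertible maps, in the stronger form where density is replaced by genericity.

\begin{defn}
We use the following classes of maps.
\begin{enumerate}
\item For oriented $M$, $\cE(M)$ is the set of $f\in C^\infty(M,M)$ with $|\deg f|\ge2$.
\item For $2\le r\le\infty$, $\cC^r(M)$ is the set of non-injective $C^r$ local diffeomorphisms of $M$, that is, of self-coverings with at least two sheets.
\item A $C^1$ map $g\colon M\to M$ is \emph{dominant} if $Dg$ is invertible at some point.
\end{enumerate}
\end{defn}

The sets $\cE(M)$ and $\cC^r(M)$ are open in $C^\infty(M,M)$ and $C^r(M,M)$ respectively, so they are Baire spaces. For oriented $M$ we have $\cC^\infty(M)\subset\cE(M)$. The class $\cE(M)$ also contains maps with critical points, such as the maps of degree two of $\mathbb S^d$, $d\ge2$. By Sard's theorem, $g$ is dominant exactly when $g(M)$ has an interior point. In particular every $C^1$ map of non-zero degree is dominant.

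\begin{thm}\label{thm:main}
Let $M$ be oriented. There is a residual set $\mathcal R\subset\cE(M)$ such that the following holds whenever $f\in\mathcal R$ and $g\in C^\infty(M,M)$ satisfy \eqref{eq:comm}.
\begin{enumerate}
\item If $g$ is dominant, then $g=f^j$ for some $j\ge0$.
\item If $f$ is a covering, then $g$ is constant or $g=f^j$ for some $j\ge0$.
\end{enumerate}
\end{thm}

For coverings we also treat finite smoothness and non-orientable manifolds.

\begin{thm}\label{thm:cover}
Let $2\le r\le\infty$. There is a residual set of maps $f\in\cC^r(M)$ for which every $C^2$ local diffeomorphism commuting with $f$ is an iterate of $f$.
\end{thm}

\begin{rem}
A map $f\in\mathcal R$ commutes with no smooth diffeomorphism other than the identity. It also has no smooth roots. Indeed, if $f=h^q$ with $q\ge1$, then $h$ is dominant and commutes with $f$. Hence $h=f^j$, and comparing degrees gives $jq=1$.
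\end{rem}

\begin{rem}
The proof needs every regular value to have at least two preimages. It does not apply to maps of degree $0$ or $\pm1$, so it does not answer Smale's original question about diffeomorphisms. When $f$ has critical points, we do not determine the non-dominant solutions of \eqref{eq:comm}.
\end{rem}

\subsection{Discussion of the results and earlier work}

For diffeomorphisms of the circle, Kopell \cite{Kopell} proved that the centralizer is trivial on a $C^r$-open and dense set when $r\ge2$. Palis and Yoccoz \cite{PY} proved generic triviality for smooth Axiom A diffeomorphisms with strong transversality, and Fisher \cite{Fisher} replaced transversality by the no-cycles condition. Burslem \cite{Burslem} treated some classes of partially hyperbolic systems. Bonatti, Crovisier and Wilkinson \cite{BCW} proved generic triviality on every closed manifold in the $C^1$ topology, using perturbations that are specific to that topology.

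The non-invertible problem was taken up by Arteaga. He proved that the centralizer is trivial on an open and dense set of immersions of the circle \cite{Arteaga92}, and on an open and dense set of expanding maps of tori \cite{Arteaga95}. In the holomorphic category, Ye \cite{Ye} proved generic triviality for rational maps of the Riemann sphere. To our knowledge, there is no earlier result for general smooth non-invertible maps in dimension $d\ge2$. The theorems above differ from these works in three respects.
\begin{enumerate}
\item The only hypothesis on $f$ is topological. For example, if $h$ is any diffeomorphism of a closed connected manifold $N$, the results apply near the map $(y,\theta)\mapsto(h(y),2\theta)$ of $N\times\mathbb S^1$.
\item In Theorem \ref{thm:main}, both $f$ and $g$ may have critical points.
\item The results hold in the $C^\infty$ topology. The sets we obtain are residual, and we do not claim that they contain open dense sets.
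\end{enumerate}

Here is the idea of the proof. Equation \eqref{eq:comm} transports the $k$-jet of $g$ at a point $x$ along the backward orbits of $x$. There are exponentially many such orbits, so volume is expanded exponentially along some of them. On such an orbit the transported jets stay bounded only if the jet at $x$ satisfies an equation with exponentially small error. We select $m$ such orbits and perturb $f$ at one point of each, independently and at random. The branching lets us choose the orbits so that they never return to the perturbed region, and so that their images under $g$ miss it. This gives $m$ independent random equations for a single jet. When $m$ is large they almost surely have no solution.

Counting preimages against Jacobians goes back to Misiurewicz and Przytycki \cite{MP}. Perturbing many inverse branches independently, in order to beat a covering number, is a device from Tsujii's work on transversality \cite{Tsujii01,Tsujii05}. We use these ideas, but no theorem from those papers.

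Section \ref{sec:base} contains the preliminaries and the choice of the point $x$. The estimates along backward orbits are proved in Section \ref{sec:est}, and the theorems are deduced in Section \ref{sec:proof}.

\section{Commuting pairs and the choice of a base point}\label{sec:base}

Fix a Riemannian metric on $M$. A set is called null if it has zero volume. For a $C^1$ map $h\colon M\to M$ we write $J_h=|\det Dh|$ and $\Crit h=\{J_h=0\}$. We use the following standard facts about such maps. The image of a null set is null, and $h(\Crit h)$ is null. Two $C^1$ maps have the same derivative at almost every point where they coincide. The area formula gives
\begin{equation}\label{eq:area}
\int_M\ \sum_{z\in h^{-1}(x)}\frac1{J_h(z)}\,\mathrm dx\le\vol(M).
\end{equation}

The manifold of $k$-jets of maps from $M$ to $M$ is denoted by $J^k(M,M)$, and we give it any Riemannian metric. The $k$-jet of $h$ at $a$ is $j^kh(a)$. Its source is $a$ and its target is $h(a)$. The linear part of a jet $\Gamma$ is written $D\Gamma$. The jets with a given source form a manifold of dimension $d\binom{d+k}{k}$.

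\subsection{Preliminaries}

Let $\cX$ be one of the spaces $\cE(M)$ and $\cC^r(M)$. Every regular value of a map in $\cX$ has at least two preimages. Let $\cG$ be the set of $f\in\cX$ such that $\Crit f$ and all the sets $\Fix f^j$, $j\ge1$, are null.

\begin{lem}\label{lem:generic}
The set $\cG$ is residual in $\cX$. If $f\in\cG$, then the sets $\Crit f^j$ and $\{f^i=f^j\}$, $i\ne j$, are null.
\end{lem}

\begin{proof}
The compact sets $\Crit f$ and $\Fix f^j$ depend upper semicontinuously on $f$. The condition that one of them has volume less than a given $\varepsilon>0$ is therefore open, and $\cG$ is a $G_\delta$ set.

The manifold $M$ has a compatible real-analytic structure, and analytic maps are dense in $C^r(M,M)$ for $r\le\infty$; see \cite[Chapter 2, Section 5]{Hirsch}. If $f\in\cX$ is analytic, then $\Crit f$ and $\Fix f^j$ are proper analytic subsets of the connected manifold $M$, because $f$ is onto and not injective. These sets are null, so $\cG$ is dense.

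A map $f\in\cG$ is a local diffeomorphism outside a closed null set. Hence preimages of null sets under $f$ are null, which gives the last assertion.
\end{proof}

We measure higher derivatives of a map $h$ at a point $a$ in normal coordinates centred at $a$ and $h(a)$.

\begin{lem}\label{lem:deriv}
Let $f\in C^\infty(M,M)$ and suppose that $\|Df\|\le\Lambda$ on $M$, where $\Lambda\ge2$. For every $j\ge1$ there is a constant $C_j$, depending on $f$, such that $\|D^jf^n\|\le C_j\Lambda^{jn}$ on $M$ for all $n\ge1$.
\end{lem}

\begin{proof}
Put $b_j(n)=\sup_M\|D^jf^n\|$. The case $j=1$ is the chain rule. Let $j\ge2$ and assume the bound for all smaller orders. Fa\`a di Bruno's formula for $f\circ f^n$ gives $b_j(n+1)\le\Lambda b_j(n)+C\Lambda^{jn}$. Since $\Lambda<\Lambda^j$, the claim follows by summing a geometric series.
\end{proof}

\subsection{The base point}

\begin{defn}
A pair $(f,g)$ is \emph{exceptional} if it satisfies \eqref{eq:comm}, $f\in\cG$, $g$ is not an iterate of $f$, and the pair has one of the following types:
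\begin{enumerate}
\item[(I)] $\cX=\cE(M)$, and $g$ is smooth and dominant;
\item[(II)] $\cX=\cC^\infty(M)$, and $g$ is smooth, non-constant and not dominant;
\item[(III)] $\cX=\cC^r(M)$, and $g$ is a $C^2$ local diffeomorphism.
\end{enumerate}
We put $O_g=\{J_g\ne0\}$ for types (I) and (III), and $O_g=\{Dg\ne0\}$ for type (II).
\end{defn}

The set $O_g$ is open and non-empty. Differentiating $f^s\circ g=g\circ f^s$ gives
\begin{equation}\label{eq:chain}
Df^s(g(z))\,Dg(z)=Dg(f^s(z))\,Df^s(z).
\end{equation}
Consequently,
\begin{equation}\label{eq:back}
f^s(z)\in O_g\ \text{ and }\ z\notin\Crit f^s\quad\Longrightarrow\quad z\in O_g .
\end{equation}

We first show that $g$ cannot be assembled from different iterates of $f$ on different parts of $M$.

\begin{lem}\label{lem:global}
If $(f,g)$ is exceptional, then the set
\[
W=\{x\in O_g\,;\ g(x)\ne f^j(x)\text{ for all }j\ge0\}
\]
has positive volume.
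\end{lem}

\begin{proof}
Let $A_j=\{g=f^j\}$, and let $A_j'\subset A_j$ be the set where also $Dg=Df^j$. The set $A_j$ is closed, $f(A_j)\subset A_j$, and $A_j\setminus A_j'$ is null. For type (II) every $A_j'$ is empty, and the lemma follows.

For the other two types, suppose that $W$ is null. By Lemma \ref{lem:generic}, so is
\[
N_0=W\cup\bigcup_j(A_j\setminus A_j')\cup\bigcup_{i\ne j}(A_i\cap A_j)\cup\bigcup_j\Crit f^j .
\]
Since $O_g$ is not null, some $A_j$ is not null. For any such $j$, choose a regular value $y$ of $g$ with
\[
y\in A_j\setminus\big(N_0\cup g(N_0)\cup f^j(N_0)\big).
\]
Then $y\in A_j'\setminus\Crit f^j$, so $y\in O_g$.

Suppose that $g(z)=y$ or $f^j(z)=y$. Then $z\notin N_0$. Moreover $z\in O_g$, in the first case because $y$ is a regular value of $g$, and in the second by \eqref{eq:back}. Hence $z\in A_i'$ for some $i$. In both cases $y$ lies on the forward orbit of $z$, so $y\in A_i$ and therefore $i=j$.

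Thus $g^{-1}(y)=f^{-j}(y)$, and $Dg=Df^j$ on this set. Counting its points gives
\[
\deg g=(\deg f)^j,
\]
where for type (III) the degree means the number of sheets. As $|\deg f|\ge2$, there is exactly one $j$ for which $A_j$ is not null. So $O_g\setminus A_j$ is null.

Since $\deg g\ne0$, the map $g$ is onto, and $g(O_g)$ has full volume by Sard's theorem. But $g(O_g)$ is contained in the union of $A_j$ and a null set. The closed set $A_j$ is then all of $M$, which means that $g=f^j$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:base}
If $(f,g)$ is exceptional, there is a point $x\in O_g$ such that
\begin{enumerate}
\item[(a)] for all $s\ge0$, $x$ is a regular point of $f^s$ and a regular value of $f^s$ and of $f^s\circ g$;
\item[(b)] $x$ is not periodic for $f$;
\item[(c)] $g(x)\ne f^s(x)$ for all $s\ge0$;
\item[(d)] $f^s(g(x))\ne x$ for all $s\ge0$.
\end{enumerate}
\end{prop}

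\begin{proof}
By Lemmas \ref{lem:generic} and \ref{lem:global} and Sard's theorem, some $x'\in O_g$ satisfies (a)--(c). Take two distinct points $p,p'\in f^{-1}(x')$. They lie in $O_g$ by \eqref{eq:back}. They inherit (a) by the chain rule, and they inherit (b) and (c) by applying $f$.

Suppose that (d) fails at both points, say $f^a(g(p))=p$ and $f^b(g(p'))=p'$. By (c) we have $a,b\ge1$. Applying $f$ gives $f^a(g(x'))=x'=f^b(g(x'))$, and so $a=b$ because $x'$ is not periodic. Then $p=f^{a-1}(g(x'))=p'$, a contradiction. Hence $p$ or $p'$ has all four properties.
\end{proof}

\section{Estimates along backward orbits}\label{sec:est}

Throughout this section $(f_0,g_0)$ is an exceptional pair of a fixed type, and $x_0$ is the point given by Proposition \ref{prop:base}. We choose constants in the following order.

Take $\Lambda\ge2$ with $\Lambda>\sup\|Df_0\|$. For types (II) and (III) we also require $\Lambda>\sup\|(Df_0)^{-1}\|$. Put $\lambda=2^{1/(4d)}$. For type (III) let $k=2$. For types (I) and (II) take an integer $k\ge2$ with
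\begin{equation}\label{eq:k}
\lambda^{k-1}\ge\Lambda^{d(d+3)+1}.
\end{equation}
Set $\kappa=(k+1)(d+k+1)$ and $\nu=d\binom{d+k}{k}$, and take an integer $m$ with
\begin{equation}\label{eq:m}
\lambda^m>\Lambda^{\kappa\nu}.
\end{equation}
Finally, take $\ell\ge1$ with $2^\ell\ge m$ and distinct points $p_1,\dots,p_m\in f_0^{-\ell}(x_0)$. We write
\[
P=\{p_1,\dots,p_m\},\qquad Z=P\cup g_0^{-1}(P).
\]

\subsection{Expanding orbits that avoid a finite set}

\begin{lem}\label{lem:Z}
The set $Z$ is finite, and its points are regular for every iterate of $f_0$. Moreover,
\begin{equation}\label{eq:Z}
f_0^s(Z)\cap P=\emptyset\quad(s\ge1),\qquad g_0(f_0^s(P))\cap P=\emptyset\quad(s\ge0).
\end{equation}
\end{lem}

\begin{proof}
We refer to properties (a)--(d) of Proposition \ref{prop:base}. By (a), the points of $P$ are regular for every iterate of $f_0$ and are regular values of $g_0$. So $g_0^{-1}(P)$ is finite. At each of its points the left side of \eqref{eq:chain} is invertible, and hence so is $Df_0^s$.

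Let $p,p'\in P$. If $f_0^s(p)=p'$ with $s\ge1$, then $f_0^s(x_0)=x_0$, against (b). If $g_0(z)=p$ and $f_0^s(z)=p'$, then
\[
g_0(x_0)=g_0(f_0^{\ell+s}(z))=f_0^{\ell+s}(p)=f_0^s(x_0),
\]
against (c). If $g_0(f_0^s(p))=p'$, then applying $f_0^\ell$ gives $f_0^s(g_0(x_0))=x_0$, against (d).
\end{proof}

For $(f,x)$ close to $(f_0,x_0)$, the equation $f^\ell(q)=x$ has a unique solution $q=p_i(f,x)$ near $p_i$, and this solution depends continuously on $(f,x)$. Let $Z^\delta$ be the union of the closed balls of radius $\delta$ centred at the points of $Z$.

\begin{lem}\label{lem:avoid}
There are $\delta>0$, an integer $L$, and neighbourhoods $\cU$ of $f_0$ in $\cX$ and $X$ of $x_0$ in $M$ with the following property. For every $f\in\cU$, almost every $x\in X$ and all sufficiently large $n\in\ell+L\mathbb N$, there are points $z_1,\dots,z_m$ such that
\[
f^{n-\ell}(z_i)=p_i(f,x),\qquad J_{f^n}(z_i)\ge\lambda^{dn},\qquad f^s(z_i)\notin Z^\delta\quad(0\le s<n-\ell).
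\]
\end{lem}

\begin{proof}
Choose integers $L>L_0\ge1$ with
\[
|Z|\,2^{-L_0}\le\tfrac14,\qquad |Z|\,L_0\,2^{-L}\le\tfrac14 .
\]
By Lemma \ref{lem:Z} we can choose $\delta$, and then $\cU$ and $X$, so that two things hold for all $f\in\cU$ and $x\in X$. First, $f^{L+L_0}$ is injective on each of the balls forming $Z^\delta$, and hence so is every lower iterate. Second, the points $p_i(f,x)$ lie outside
\[
E_f=\bigcup_{s=1}^{L_0}f^s(Z^\delta).
\]

Let $w\notin E_f$ be a regular value of all iterates of $f$. Its preimages are again regular values of all iterates. Selecting two preimages at each step, we build a binary tree of depth $L$ with root $w$. It has $2^s$ distinct points at depth $s$, and $2^L$ paths from depth $1$ to depth $L$.

No point at a depth $1\le s\le L_0$ lies in $Z^\delta$, because $w\notin E_f$. At a depth $L_0<s\le L$, each ball of $Z^\delta$ contains at most one point of the tree, by injectivity of $f^s$. So the number of paths that meet $Z^\delta$ is at most
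\[
\sum_{s>L_0}|Z|\,2^{L-s}\le2^L/4 .
\]
The set $E_f$ is a union of $|Z|L_0$ sets, on each of which $f^L$ is injective. So at most $|Z|L_0\le2^L/4$ paths end in $E_f$. There remain at least $2^{L-1}\ge2^{L/2}$ paths that avoid $Z^\delta$ and end outside $E_f$.

Now let $x\in X$ be a regular value of all iterates of $f$. We start from $w=p_i(f,x)$ and repeat the construction at each end point. For $n\in\ell+L\mathbb N$ this yields at least $2^{(n-\ell)/2}$ distinct points $z$ with $f^{n-\ell}(z)=p_i(f,x)$ and $f^s(z)\notin Z^\delta$ for $0\le s<n-\ell$.

By \eqref{eq:area}, Markov's inequality and the Borel--Cantelli lemma, almost every $x$ satisfies
\[
\sum_{z\in f^{-n}(x)}\frac1{J_{f^n}(z)}\le n^2
\]
for all large $n$. One of the points just constructed then has $J_{f^n}(z)\ge n^{-2}2^{(n-\ell)/2}$. For large $n$ this exceeds $2^{n/4}=\lambda^{dn}$.
\end{proof}

The next statement collects what we need from this construction.

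\begin{prop}\label{prop:config}
There are open neighbourhoods $\cU$ of $f_0$ and $X$ of $x_0$, disjoint closed balls $B_1,\dots,B_m$ with union $B$, and a compact neighbourhood $\cK$ of $j^kg_0(M)$ in $J^k(M,M)$ with the following properties.
\begin{enumerate}
\item[(a)] Every $f\in\cU$ satisfies $\|Df\|\le\Lambda$. For types \textup{(II)} and \textup{(III)} it also satisfies $\|(Df)^{-1}\|\le\Lambda$.
\item[(b)] A jet in $\cK$ with source in $X$ has non-zero linear part. For type \textup{(I)} this linear part is invertible.
\item[(c)] For type \textup{(III)}, every jet in $\cK$ has invertible linear part. Moreover, for this type, the targets $b,b'$ of two jets in $\cK$ with a common source satisfy $\dist(b,b')\le\Lambda\dist(f(b),f(b'))$ for all $f\in\cU$.
\item[(d)] For every $f\in\cU$ there are a point $x\in X$, points $q_i\in\operatorname{int}B_i$ with $f^\ell(q_i)=x$, and an infinite set $\mathcal N$ of integers larger than $\ell$, such that for each $n\in\mathcal N$ there are points $z_1,\dots,z_m$ with
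\[
f^{n-\ell}(z_i)=q_i,\qquad J_{f^n}(z_i)\ge\lambda^{dn}.
\]
For $0\le s<n$, the point $f^s(z_i)$ lies outside $B$ unless $s=n-\ell$. For all $0\le s<n$, every jet in $\cK$ with source $f^s(z_i)$ has its target outside $B$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with $\delta$, $\cU$ and $X$ from Lemma \ref{lem:avoid}. Let $T$ be the union of the closure of $M\setminus Z^\delta$ and a closed neighbourhood of the finite set $\bigcup_{s=0}^\ell f_0^s(P)$. By \eqref{eq:Z} and the definition of $Z$, the compact set $g_0(T)$ misses $P$ if that neighbourhood is small.

Choose disjoint closed balls $B_i$ centred at $p_i$, of radius at most $\delta$, that miss $g_0(T)$ and $\bigcup_{s=1}^\ell f_0^s(P)$. Shrink $\cU$ and $X$ so that (a) holds, $\overline X\subset O_{g_0}$, and for all $f\in\cU$ and $x\in X$,
\begin{gather*}
p_i(f,x)\in\operatorname{int}B_i,\qquad f^s(p_i(f,x))\in T\quad(0\le s\le\ell),\\
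f^s(p_i(f,x))\notin B\quad(1\le s\le\ell).
\end{gather*}

The jets with source in $T$ and target in $B$ form a closed set disjoint from $j^kg_0(M)$. The same is true of the jets with source in $\overline X$ whose linear part violates (b). Take $\cK$ disjoint from both sets. Then (b) holds, and (d) follows from Lemma \ref{lem:avoid} with $q_i=p_i(f,x)$.

For type (III), after shrinking $\cU$ there is $\delta_0>0$ such that $\dist(b,b')\le\Lambda\dist(f(b),f(b'))$ whenever $f\in\cU$ and $\dist(b,b')\le\delta_0$. Shrink $\cK$ so that each of its jets has invertible linear part and has its target within $\delta_0/2$ of the image of its source under $g_0$. This gives (c).
\end{proof}

\subsection{The jet equations under a random perturbation}\label{sec:jets}

Fix a map $f\in\cU$ of class $C^\infty$, and let $x$, $q_i$ and $\mathcal N$ be as in Proposition \ref{prop:config}(d). For each $n\in\mathcal N$ fix the points $z_i$ as well.

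Let $\mathcal P$ be the space of homogeneous polynomial maps $\R^d\to\R^d$ of degree $k$, with a Euclidean norm. Let $\chi\in C_c^\infty(\R^d)$ be equal to $1$ near the origin. For $t=(t_1,\dots,t_m)\in\mathcal P^m$ define, in normal coordinates centred at $q_i$,
\[
\psi_t(\xi)=\xi+\chi(\xi)\,t_i(\xi),
\]
and extend $\psi_t$ by the identity. We take the support of $\chi$ so small that its copy in the $i$th chart lies in $\operatorname{int}B_i$. Put
\[
f_t=f\circ\psi_t .
\]
There is $\tau>0$ such that $f_t$ is well defined and belongs to $\cU$ for all $t$ in
\[
Q=\{t\in\mathcal P^m\,;\ |t_i|\le\tau\text{ for all }i\}.
\]
The map $f_t$ equals $f$ outside $B$ and has the same $(k-1)$-jet as $f$ at each $q_i$. It tends to $f$ in $C^\infty$ as $t\to0$. By Proposition \ref{prop:config}(d), $f_t^s(z_i)=f^s(z_i)$ for $0\le s\le n$, and
\begin{equation}\label{eq:Ht}
f_t^n=f^\ell\circ\psi_t\circ f^{n-\ell}\quad\text{near }z_i .
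\end{equation}
In particular $Df_t^n(z_i)=Df^n(z_i)$, since $k\ge2$. Let $\mathbb P$ be the uniform probability measure on $Q$.

\begin{defn}
Let $n\in\mathcal N$ and $t\in Q$. An \emph{$n$-solution for $t$} is a family of jets $\Gamma_{i,s}\in\cK$, $1\le i\le m$, $0\le s\le n$, with sources $f^s(z_i)$ and targets $b_{i,s}$, such that $\Gamma_{i,n}=R$ does not depend on $i$ and
\begin{equation}\label{eq:jet}
\Gamma_{i,s+1}\circ j^kf_t(f^s(z_i))=j^kf_t(b_{i,s})\circ\Gamma_{i,s}\qquad(0\le s<n).
\end{equation}
We write $w_i=b_{i,0}$. The set of $t\in Q$ that admit an $n$-solution is denoted by $S_n$.
\end{defn}

The set $S_n$ is compact because $\cK$ is. In the rest of this section $n\in\mathcal N$ is large. The constants in $\lesssim$ and $O(\cdot)$ may depend on everything fixed so far, but not on $n$, on $t$, or on the $n$-solution.

For an $n$-solution, the targets $b_{i,s}$ with $s<n$ lie outside the closed set $B$. So $f_t$ can be replaced by $f$ on the right side of \eqref{eq:jet}. Composing these relations, we obtain $b_{i,s}=f^s(w_i)$ and
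\begin{equation}\label{eq:total}
j^kf^n(w_i)\circ\Gamma_{i,0}=R\circ j^kf_t^n(z_i).
\end{equation}
The parameter now appears only on the right, and only through $t_i$. The linear part of \eqref{eq:total} is
\begin{equation}\label{eq:linear}
Df^n(w_i)\,D\Gamma_{i,0}=DR\,Df^n(z_i).
\end{equation}
We claim that
\begin{equation}\label{eq:inverse}
\|Df^n(w_i)^{-1}\|\le\Lambda^{dn}.
\end{equation}
For types (II) and (III) this follows from Proposition \ref{prop:config}(a). For type (I), compactness of $\cK$ and Proposition \ref{prop:config}(b) bound $|\det D\Gamma_{i,0}|$ from above and $|\det DR|$ from below. Then \eqref{eq:linear} gives $J_{f^n}(w_i)\gtrsim\lambda^{dn}$, so $J_{f^n}(w_i)\ge1$ for large $n$. Together with $\|Df^n\|\le\Lambda^n$, this proves \eqref{eq:inverse}.

Put $\sigma_i=\|Df^{n-\ell}(z_i)\|$, and choose unit vectors $v_i,e_i$ with $Df^{n-\ell}(z_i)v_i=\sigma_ie_i$. These depend on $n$ but not on $t$. The lower bound on the Jacobian at $z_i$ gives
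\begin{equation}\label{eq:sigma}
\sigma_i\ge\Lambda^{-\ell}\|Df^n(z_i)\|\ge\Lambda^{-\ell}\lambda^n .
\end{equation}
We shall use the two scales
\[
\eta=\Lambda^{-\kappa n},\qquad\rho=\Lambda^{-(d+3)n}.
\]

\begin{lem}\label{lem:compare}
Consider $n$-solutions for $t$ and for $\tilde t$, and mark the objects of the second by a tilde. Suppose that $\dist(R,\tilde R)\le\eta$, and that $\dist(w_i,\tilde w_i)\le\rho$ for some $i$. Then
\begin{equation}\label{eq:slab}
\big|DR\,Df^\ell(q_i)\,(t_i-\tilde t_i)(e_i)\big|\lesssim\sigma_i^{-k}\big(1+\|Df^n(w_i)\|\big).
\end{equation}
\end{lem}

\begin{proof}
We use normal coordinates centred at $z_i$, $x$, $w_i$ and $f^n(w_i)$, and identify jets with their Taylor polynomials. The coefficients of all the jets from $\cK$ that occur are bounded, and those of $R-\tilde R$ are $O(\eta)$.

Let $F$ represent $f^n$ on the ball of radius $\rho$ about $w_i$, so that $F(0)=0$. The image of this ball has radius at most $\Lambda^n\rho$. Changes between normal coordinates at nearby centres have uniformly bounded derivatives. Hence Lemma \ref{lem:deriv} gives $\|D^jF\|\lesssim\Lambda^{jn}$ on the ball, for $1\le j\le k+1$.

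Introduce the curves
\[
\gamma(u)=\Gamma_{i,0}(uv_i),\qquad\alpha(u)=f_t^n(uv_i),
\]
and likewise $\tilde\gamma$ and $\tilde\alpha$. By \eqref{eq:total}, $F\circ\gamma$ and $R\circ\alpha$ have the same derivatives at $u=0$ up to order $k$. The same is true of $F\circ\tilde\gamma$ and $\tilde R\circ\tilde\alpha$. All derivatives of curves below are taken at $u=0$. Set
\[
\Delta_j=\max_{0\le a\le j}|\gamma^{(a)}-\tilde\gamma^{(a)}| .
\]

At order zero we have $\Delta_0\le\rho$. Taylor's formula and \eqref{eq:inverse} give
\[
\eta\gtrsim|F(\tilde\gamma(0))-F(0)|\ge\big(\Lambda^{-dn}-O(\Lambda^{2n}\rho)\big)\Delta_0\ge\tfrac12\Lambda^{-dn}\Delta_0 .
\]
For $1\le j\le k$, Fa\`a di Bruno's formula gives
\begin{equation}\label{eq:left}
(F\circ\gamma)^{(j)}-(F\circ\tilde\gamma)^{(j)}
=DF(0)\big(\gamma^{(j)}-\tilde\gamma^{(j)}\big)+O\big(\Lambda^{(k+1)n}\Delta_{j-1}\big).
\end{equation}

On the other side, $\alpha(0)=\tilde\alpha(0)=0$. By \eqref{eq:Ht} and Lemma \ref{lem:deriv}, the derivatives of $\alpha$ and $\tilde\alpha$ up to order $k$ are $O(\Lambda^{kn})$. By \eqref{eq:Ht} again, they agree up to order $k-1$, while
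\[
\alpha^{(k)}-\tilde\alpha^{(k)}=k!\,\sigma_i^k\,Df^\ell(q_i)\,(t_i-\tilde t_i)(e_i).
\]
Therefore
\begin{equation}\label{eq:right}
(R\circ\alpha)^{(j)}-(\tilde R\circ\tilde\alpha)^{(j)}=O(\Lambda^{kn}\eta)+
\begin{cases}
0,&j<k,\\
k!\,\sigma_i^k\,DR\,Df^\ell(q_i)\,(t_i-\tilde t_i)(e_i),&j=k.
\end{cases}
\end{equation}

The left sides of \eqref{eq:left} and \eqref{eq:right} are equal. Put $\theta=\Lambda^{(d+k+1)n}$, so that $\eta=\theta^{-k-1}$. For $1\le j<k$, \eqref{eq:inverse} yields $\Delta_j\lesssim\theta(\eta+\Delta_{j-1})$. Since $\Delta_0\lesssim\theta\eta$, it follows that
\[
\Delta_{k-1}\lesssim\theta^k\eta=\theta^{-1}.
\]
For $j=k$ both error terms are thus $O(1)$. As $\gamma^{(k)}$ and $\tilde\gamma^{(k)}$ are bounded and $DF(0)=Df^n(w_i)$, we obtain \eqref{eq:slab}.
\end{proof}

\begin{lem}\label{lem:prob}
We have $\mathbb P(S_n)\lesssim(\Lambda^{\kappa\nu}\lambda^{-m})^n$. In particular $\mathbb P\big(\bigcap_{n\in\mathcal N}S_n\big)=0$.
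\end{lem}

\begin{proof}
By Proposition \ref{prop:config}(b) and compactness, $\|DR\|$ is bounded below for all $R\in\cK$ with source $x$. Also $Df^\ell(q_i)$ is a fixed invertible map. Testing on the polynomials $\xi\mapsto\langle\xi,e_i\rangle^ka$, $a\in\R^d$, we see that the norm of the linear map
\[
\mathcal P\ni t_i\longmapsto DR\,Df^\ell(q_i)\,t_i(e_i)
\]
is bounded below, uniformly in $R$ and $n$. The variables $t_i$ are independent. Hence, for fixed $R$ and $t$ and every $\varepsilon>0$,
\begin{equation}\label{eq:prob}
\mathbb P\Big\{\tilde t\,;\ \big|DR\,Df^\ell(q_i)\,(t_i-\tilde t_i)(e_i)\big|\le\varepsilon\text{ for all }i\Big\}\lesssim\varepsilon^m .
\end{equation}
Partition the compact set of jets in $\cK$ with source $x$ into $O(\eta^{-\nu})$ cells of diameter at most $\eta$.

\emph{Types \textup{(I)} and \textup{(II)}.} Partition $M$ into $O(\rho^{-d})$ cells of diameter at most $\rho$. Sort the $n$-solutions, for all parameters, according to the cells that contain $R,w_1,\dots,w_m$. There are $O(\eta^{-\nu}\rho^{-dm})$ classes. In each non-empty class fix one solution, with parameter $t$ and final jet $R$. By Lemma \ref{lem:compare} and \eqref{eq:sigma}, all parameters occurring in that class lie in the event \eqref{eq:prob} with $\varepsilon\lesssim\Lambda^n\lambda^{-kn}$. Using \eqref{eq:k}, we get
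\[
\mathbb P(S_n)\lesssim\eta^{-\nu}\big(\Lambda^{d(d+3)+1}\lambda^{-k}\big)^{mn}\le\Lambda^{\kappa\nu n}\lambda^{-mn}.
\]

\emph{Type \textup{(III)}.} Sort the $n$-solutions according to the cell of $R$ alone. For two solutions in one class, $n$ applications of Proposition \ref{prop:config}(c) give
\[
\dist(w_i,\tilde w_i)\le\Lambda^n\dist(b_{i,n},\tilde b_{i,n})\lesssim\Lambda^n\eta ,
\]
which is at most $\rho$ for large $n$. So Lemma \ref{lem:compare} applies for every $i$. The inverses $(D\Gamma_{i,0})^{-1}$ are uniformly bounded, and \eqref{eq:linear} gives $\|Df^n(w_i)\|\lesssim\sigma_i$. Since $k=2$, the right side of \eqref{eq:slab} is $O(\sigma_i^{-1})=O(\lambda^{-n})$. By \eqref{eq:prob} we again get $\mathbb P(S_n)\lesssim\eta^{-\nu}\lambda^{-mn}$.

The last assertion follows from \eqref{eq:m}.
\end{proof}

\section{Triviality of the centralizer}\label{sec:proof}

\subsection{The local result}

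The estimates of Section \ref{sec:est} remove all commuting pairs near a given exceptional one.

\begin{thm}\label{thm:local}
Let $(f_0,g_0)$ be an exceptional pair, and let $k$, $\cU$ and $\cK$ be as in Section \ref{sec:est}. Let $\mathcal B$ be the set of maps in $\cU$ that commute with some $g\in C^k(M,M)$ satisfying $j^kg(M)\subset\cK$. Then $\mathcal B$ is nowhere dense in $\cX$.
\end{thm}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Smooth maps are dense in $\cU$. It therefore suffices to approximate a given smooth $f\in\cU$ by maps outside $\overline{\mathcal B}$. We use the family $f_t$ of Section \ref{sec:jets}.

Suppose that $f_t\in\overline{\mathcal B}$, and let $n\in\mathcal N$. Take maps $h_a\in\mathcal B$ with $h_a\to f_t$ in $\cX$ as $a\to\infty$. Let $g_a$ commute with $h_a$ and satisfy $j^kg_a(M)\subset\cK$. We have $f_t^n(z_i)=x$, and $Df_t^n(z_i)$ is invertible. So for large $a$ there are points $z_{i,a}\to z_i$ with $h_a^n(z_{i,a})=x$. The finitely many jets
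\[
j^kg_a\big(h_a^s(z_{i,a})\big),\qquad1\le i\le m,\quad0\le s\le n,
\]
lie in $\cK$. Along a subsequence they converge to jets $\Gamma_{i,s}\in\cK$ with sources $f^s(z_i)$. The jet $\Gamma_{i,n}$ is the limit of $j^kg_a(x)$, so it does not depend on $i$. For each of the three types, convergence in $\cX$ implies convergence in $C^k$. Thus the identity $g_a\circ h_a=h_a\circ g_a$ gives \eqref{eq:jet} in the limit, and $t\in S_n$.

We have shown that $f_t\in\overline{\mathcal B}$ implies $t\in\bigcap_{n\in\mathcal N}S_n$. By Lemma \ref{lem:prob}, $f_t\notin\overline{\mathcal B}$ for almost every $t\in Q$, and in particular for some $t$ arbitrarily close to $0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:cover}]
Fix one of the three types. Let $\mathcal Y=C^\infty(M,M)$ for types (I) and (II), and $\mathcal Y=C^2(M,M)$ for type (III). Each exceptional pair of this type has the open neighbourhood
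\[
\cU\times\{g\in\mathcal Y\,;\ j^kg(M)\subset\operatorname{int}\cK\}
\]
in $\cX\times\mathcal Y$, where $k$, $\cU$ and $\cK$ depend on the pair. The space $\cX\times\mathcal Y$ is second countable, so countably many of these neighbourhoods cover all exceptional pairs of the given type. By Theorem \ref{thm:local}, the maps $f$ that occur in such pairs form a meagre subset of $\cX$.

For Theorem \ref{thm:cover}, remove the meagre set of type (III) from the residual set $\cG\subset\cC^r(M)$. For Theorem \ref{thm:main}, recall that $\cC^\infty(M)$ is open in $\cE(M)$, and define $\mathcal R$ by removing the meagre sets of types (I) and (II) from $\cG\subset\cE(M)$. Let $f\in\mathcal R$ commute with a smooth map $g$. If $g$ is dominant, it is an iterate of $f$, since otherwise $(f,g)$ would be exceptional of type (I). If $f$ is a covering and $g$ is not dominant, then $g$ is constant, since otherwise $(f,g)$ would be exceptional of type (II).
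\end{proof}

\end{document}
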